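\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathcal T}
\newcommand{\lk}{\operatorname{lk}}

\title{Tying a knot can lower the crossing number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a composite knot can have fewer crossings than one of its summands: for every nontrivial knot $J$, the difference $c(K)-c(K\#J)$ is unbounded above. Thus a satellite knot can have fewer crossings than its companion, which answers Problem 1.67 of Kirby's list in the negative. For every nontrivial companion and every positive winding number we also construct satellites with fewer crossings than their pattern. In particular, the crossing number of prime knots is monotone neither under epimorphisms of knot groups nor under ribbon concordance.
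\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The crossing number $c(K)$ of a knot or link $K\subset S^3$ is the least number of crossings in a diagram of $K$. We are concerned with its behavior under satellite operations. Given a knot $P$ in the solid torus, the \emph{pattern}, and a knot $J$, the \emph{companion}, let $P(J)$ be the image of $P$ when the solid torus is tied in $J$ with zero framing. If $P$ meets a meridian disc once, then $P(J)=K\#J$, where $K=P(U)$ and $U$ is the unknot.

Is a satellite at least as hard to draw as its companion? This is \cite[Problem 1.67]{Kirby}, see also \cite{Lac14,Mal}. Its first case asks whether
\begin{equation}\label{eq:question}
 c(K\#J)\ge c(K)\qquad\text{for all knots $K$ and $J$.}
\end{equation}
Inequality \eqref{eq:question} is much weaker than the additivity $c(K\#J)=c(K)+c(J)$, which is known for adequate knots \cite{LT} and for torus knots \cite{Diao,Gruber}. Baker--Motegi \cite{BM} answered the satellite question positively for highly twisted members of certain twist families. For general knots the known estimates lose a constant factor. Lackenby \cite{Lac09} proved $c(K\#J)\ge (c(K)+c(J))/152$, and Qiu--Wang \cite{QW} replaced $152$ by $16$. For satellites, Lackenby \cite{Lac14} proved $c(P(J))\ge10^{-13}c(J)$, and Ketchell \cite{Ket} obtained a bound that involves the wrapping number.

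Our first main result says that \eqref{eq:question} fails for every nontrivial $J$.

\begin{theorem}\label{th:sum}
For every nontrivial knot $J$ and every $d>0$ there is a prime knot $K$ such that
\[
 c(K\#J)\le c(K)-d.
\]
In particular, a satellite knot can have smaller crossing number than its companion.
\end{theorem}

So the estimates just quoted must lose a constant factor. Theorem~\ref{th:sum} is the case $m=1$ of our second main result, which compares a satellite with its pattern.

\begin{theorem}\label{th:pattern}
For every nontrivial knot $J$, every integer $m\ge1$ and every $d>0$ there is a pattern $P$ with winding number and wrapping number $m$ such that
\[
 c(P(J))\le c(P(U))-d.
\]
The knot $P(U)$ is prime, and so is $P(J)$ if $m\ge2$.
\end{theorem}

Kitano--Suzuki \cite{KS} order the prime knots by the existence of an epimorphism between their groups, and ask whether the crossing number respects this order. Another order is given by Gordon's ribbon concordance \cite{Gordon}. The crossing number respects neither.

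\begin{corollary}\label{co:orders}
For every $d>0$ there are prime knots $K'$ and $K$ with $c(K')\le c(K)-d$ such that
\begin{enumerate}
\item the exterior of $K'$ maps with degree one onto the exterior of $K$, and hence the group of $K'$ surjects onto the group of $K$;
\item $K'\ge K$ in the ribbon concordance order.
\end{enumerate}
\end{corollary}

Let us describe the proof. We first work with a graph in a box. Its edges carry weights, and a crossing costs the product of two weights. A very heavy grid acts as a metric for all other edges. Obstacles are placed along the pages of an arc presentation of $J$, so that a certain light edge has a short route once $J$ is tied in it, and no short route otherwise. The difficulty is that the obstacles could use the short route as well. We prevent this by a device which a strand can pass cheaply only if it crosses itself very often. A light strand can afford this, but two heavy strands cannot both pass, see Lemma~\ref{la:gate}. We then turn the graph into a link, and join the components by long twist regions. The Kauffman bracket and hyperbolic Dehn filling show that each of these regions is visible in a minimal diagram.

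Edge weights and drawings pinned to the boundary of a disc are standard tools for crossing numbers of graphs, see \cite{CM,Schaefer}. The expansion of the bracket under twisting is also well known, see \cite{CK}. Additivity under connected sum was disproved for the width by Blair--Tomova \cite{BT} and for the unknotting number by Brittenham--Hermiller \cite{BH}.

\begin{remark}
\leavevmode
\begin{enumerate}
\item We do not decide whether $c(P(J))\ge c(J)$ holds for patterns of wrapping number at least two.
\item Our knots are very large, and the relative drop of the crossing number is tiny.
\item Additivity of the crossing number is asserted in the preprint \cite{Kaw}. Theorem~\ref{th:sum} is incompatible with that assertion. We have not examined the argument given there.
\end{enumerate}
\end{remark}

\subsection*{Notation}
We work in the piecewise linear category. Diagrams are projections to the $(x,y)$-plane; $x$ grows to the east, $y$ to the north, and $z$ is the height. The \emph{linking graph} of a link has the components as vertices, two being adjacent if their linking number is nonzero. A link with connected linking graph is non-split.

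\section{Preliminary results}
We use the following standard facts. For (a) see \cite{Cromwell}, for (b)--(d) see \cite{Martelli}, for (e) see \cite{Adams}, and for (f) see \cite{Thurston}.

\begin{theorem}\label{th:facts}
\leavevmode
\begin{enumerate}
\item[(a)] Every knot has an arc presentation: it lies in $\alpha$ half-planes with a common axis, meets the axis in $\alpha$ points, and has one arc in each half-plane.
\item[(b)] The exterior of a non-split link is cut by its JSJ tori into hyperbolic and Seifert fibered pieces. The tori and the hyperbolic metrics are unique up to isotopy.
\item[(c)] Fill some cusps of a finite-volume hyperbolic $3$-manifold along slopes that tend to infinity. The results are eventually hyperbolic, the cores are geodesics whose lengths tend to zero, and the lengths of all other primitive closed geodesics are bounded below.
\item[(d)] An essential surface of negative Euler characteristic in a Seifert fibered space meets every boundary torus.
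\item[(e)] Disjoint, non-parallel, essential thrice-punctured spheres in a finite-volume hyperbolic $3$-manifold can be made totally geodesic. Cutting along them and regluing with half twists gives a hyperbolic manifold.
\item[(f)] A disc bounded by the axis of an oriented closed braid and meeting the braid only positively is a fiber of the complement of braid and axis. Two disjoint fibers cut this complement into two products.
\end{enumerate}
\end{theorem}

Let $\Pi$ be a rectangle in the plane and $Q=\Pi\times[-1,1]$. A \emph{weighted tangle} is a finite graph in $Q$ whose edges $e$ have positive integer weights $w_e$. It meets $\partial Q$ in vertices of degree one on the side walls, the \emph{pins}. A diagram of the tangle is a generic projection of its image under a homeomorphism of $Q$ that fixes $\partial Q$ pointwise. In a diagram $D$, a crossing of two \emph{different} edges $e,e'$ costs $w_ew_{e'}$, and $\|D\|$ is the total cost.

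\subsection{Uniqueness of spanning discs}
A disc bounded by a component of an oriented link is called \emph{positive} if its interior meets the link transversally, at least once, and only positively.

\begin{lemma}\label{la:discs}
Let the components $C_1,\dots,C_N$ of an oriented link $\Lambda$ bound disjoint positive discs $\Delta_1,\dots,\Delta_N$. Assume for each $v$ that
\begin{enumerate}
\item[(i)] the components that pierce $\Delta_v$ form an oriented closed braid with axis $C_v$;
\item[(ii)] the components disjoint from $\Delta_v$ form a non-split link.
\end{enumerate}
Then two positive discs for $C_v$ with disjoint interiors cobound a ball that meets $\Lambda\setminus C_v$ in a product of arcs. Moreover, let $\Lambda'$ be obtained from $\Lambda$ by inserting a braid at each $\Delta_v$. Then any system of disjoint positive discs for $C_1,\dots,C_N\subset\Lambda'$ is carried to $(\Delta_v)$ by an isotopy preserving $\Lambda'$.
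\end{lemma}
\begin{proof}
The number of intersections of a positive disc with a component is a linking number. So two positive discs for $C_v$ meet only the closed braid in (i). By Theorem~\ref{th:facts}(f), both balls that they cobound meet this braid in a product. By (ii), all other components lie in one of the balls. This proves the first claim.

Next, let $\Delta$ be a positive disc for $C_v\subset\Lambda'$ whose interior misses all discs $\Delta_u$. We may confine the inserted braids to thin cylinders that miss $\Delta$, so $\Delta$ is also a positive disc for $\Lambda$. The product ball between $\Delta$ and $\Delta_v$ misses $C_u$, and hence $\Delta_u$, for $u\ne v$. It is also a product for $\Lambda'$. So we may replace $\Delta_v$ by $\Delta$ through an isotopy.

Now let $(\Delta'_v)$ be the given system. Isotope $(\Delta_v)$ so that the interiors of the two systems meet in as few circles as possible. Suppose that a circle remains. Take an innermost subdisc $\delta'$ of the system $(\Delta'_v)$. Its boundary bounds a subdisc $\delta$ of some $\Delta_v$. The sphere $\delta\cup\delta'$ has intersection number zero with $\Lambda'$, so exchanging $\delta$ for $\delta'$ gives a positive disc. After a small push it is a disc $\Delta$ as above, with fewer circles of intersection. This is a contradiction. Hence the interiors are disjoint, and we replace each $\Delta_v$ by $\Delta'_v$.
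\end{proof}

\section{A weighted tangle with a knotted shortcut}\label{s:tangle}
Fix a nontrivial knot $J$, an integer $m\ge1$, and an arc presentation of $J$. Number the points on the axis $1,\dots,\alpha$ and the half-planes, in cyclic order, $0,\dots,\alpha-1$. Let $E_i=\{a_i<b_i\}$ be the ends of the arc in the $i$-th half-plane. Set
\[
 \nu_0=b_0-a_0,\qquad \nu=\sum_{i\ge1}(b_i-a_i),\qquad H=m(\nu+\nu_0+1),\qquad \delta=\frac1{10\alpha^2},
\]
and fix an integer $f>(\nu+1)(1+1/\delta)$.

\subsection{The cross-section}
Let $\Sigma=[0,3]\times[-1,1]$, with coordinates $(x,z)$. The following objects are drawn in $\{x\ge2,\ |z|<\frac12\}$.

Take a point $o$ near $(3,0)$ and $\alpha$ arcs from $o$, the \emph{legs}, which are otherwise disjoint and are numbered cyclically like the half-planes. Leg $0$ runs straight to $(3,0)$. The other legs end on the line $x=2$, close to $(2,0)$. Fix distinct vertical lines $\lambda_1,\dots,\lambda_{\alpha-1}$ between $x=2$ and $o$. For $i\ge1$, leg $i$ zigzags across $\lambda_i$ and crosses each other $\lambda_{i'}$ once. Along leg $i$ choose $f$ disjoint short transverse arcs, the \emph{doors}, with consecutive doors on opposite sides of $\lambda_i$.

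At each end of each door attach a short horizontal \emph{segment}, and mark its ends and its midpoint. The $x$-ranges of the segments are disjoint and miss the lines $\lambda_i$. The legs cut $\Sigma\cap\{x>2\}$ into $\alpha$ sectors. In each sector, join the segments to a tree by arcs between marked points that avoid the doors. In each of the two sectors next to leg $0$, join a marked point to the side $x=3$ by one more arc. Let $Y$ be the resulting forest.

Choose one door on each leg $i\ge1$. Together with $Y$ these doors form a tree which meets $\partial\Sigma$ in two points, one on either side of $(3,0)$. Therefore
\begin{equation}\label{eq:twodiscs}
 \text{this tree cuts $\Sigma$ into two discs, one containing $o$ and the other containing $\{x\le2\}$.}
\end{equation}

\subsection{The tangle}
Let $\Pi=[0,3]\times[\frac34,\alpha+\frac14]$. We cut it into rows: the \emph{stations} $|y-a|\le\frac14$, for $1\le a\le\alpha$, and the \emph{barriers} $|y-j-\frac12|\le\frac14$, for $1\le j<\alpha$. We cut it into columns by the line $x=1$, the lines $\lambda_i$, and further lines in $x>2$. Each column contains at most one marked point, and the three marked points of a segment lie in consecutive columns. The column $x\le1$ is the \emph{corridor}. The part of barrier $j$ with $x\ge1$ is the \emph{zone} $Z_j$.

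We choose, in this order, a small rational $\eps>0$, large integers $u$ and $t$, and a large integer $n$, divisible enough to make all weights that depend on it even. Put
\[
 w=n^3,\qquad k=n^4,\qquad W=n^5,\qquad \Gamma=n^{10}.
\]
Constants in $O(\cdot)$ are independent of $n$. The tangle $\T$ has the following parts.

\smallskip
\emph{The frame} consists of the lines between the rows and between the columns, at height $-\frac78$, with vertices where they meet. Each edge has a \emph{toll}, and its weight is $\Gamma$ times its toll. The tolls are:
\begin{itemize}
\item $H$ on the edges that bound a zone;
\item $\frac12$ on the edges between two rows in the corridor;
\item $\delta$ on the edge of $\lambda_i$ in station $a$, if $a\notin E_i$;
\item on the first and the second line crossed by a segment, $2^j\eps$ and $2^{\alpha-j}\eps$ in barrier $j$, and $2^\alpha\eps$ in every station;
\item $\eps$ on all other edges.
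\end{itemize}
The \emph{length} of a path is the sum of the tolls at its crossings with the frame.

\smallskip
\emph{Tracks.} For each marked point $p$, put a vertex, called a \emph{bead}, at $p$ in each plane $y=j+\frac12$. Take $t$ paths, the \emph{tracks} of $p$, which run side by side in the $y$-direction from the south wall to the north wall. They all pass through the beads of $p$ and are otherwise disjoint. Their edges have weight $w$.

\smallskip
\emph{Ties and fences.} In the plane $y=j+\frac12$ place a copy $Y_j$ of $Y$. The first and the second half of each segment are edges of weights $2^{\alpha-j}uw$ and $2^juw$, called \emph{ties}. The other edges of $Y_j$ are \emph{fences} and have weight $2$.

\smallskip
\emph{Wires and gates.} In each barrier there are $2k$ \emph{wires} $r_1,\dots,r_k,s_1,\dots,s_k$ of weight $W$. They run from the west wall to the east wall, monotonically in $x$.
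\begin{itemize}
\item For $x\le\frac32$ they have constant heights in $(-\frac12,\frac12)$, increasing in the order $r_1,s_1,r_2,s_2,\dots,r_k,s_k$. For $x\ge2$ the $r_i$ have height $\frac34$ and the $s_i$ have height $-\frac34$.
\item In the corridor, the $s_i$ lie south and the $r_i$ north of the middle line of the barrier. From south to north their west pins are $s_1,\dots,s_k,r_1,\dots,r_k$. Each family projects to $k$ pairwise crossing tangents of a parabola, chosen so that every wire borders the convex region between the two families.
\item In $1<x<\frac32$ the two families change sides, each $r_i$ crossing each $s_{i'}$ once. There are no further crossings of wires, and for $x\ge\frac32$ the wires avoid the middle line.
\end{itemize}
Thus any two wires of a barrier cross exactly once. The \emph{gate} of the barrier is an edge of weight $W$ at height $-\frac78$. It runs along the middle line from the west wall to a new vertex on the frame line $x=1$.

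\smallskip
\emph{Light edges.} There are two edges $\ell$ and $\ell^*$ of weight $m$. The edge $\ell$ consists of $\{o\}\times[a_0,b_0]$ and the copies of leg $0$ at $y=a_0$ and $y=b_0$. The edge $\ell^*$ has height $\frac78$. It starts on the east wall just south of $y=a_0$, runs west to the corridor, follows the corridor, and returns just north of $y=b_0$.

\smallskip
We tilt the planes $y=\mathrm{const}$ slightly to make the projection generic, and do not mention this again. The result is the \emph{standard diagram}. Let $B$ be the cost of its crossings of the five kinds
\begin{equation}\label{eq:kinds}
 \text{wire--frame,\quad wire--wire,\quad wire--track,\quad track--frame,\quad tie--frame.}
\end{equation}
They contribute $O(n^{19})$, $O(n^{18})$, $O(n^{12})$, $O(n^{13})$ and $O(n^{13})$, respectively.

\begin{proposition}\label{pr:upper}
Tie $J$ in $\ell$, inside a ball that misses the rest of $\T$, and call the new edge $\ell_J$. Replace every edge $e$ by $w_e$ parallel strands, the local knot having zero framing. If $\eps$ is small and $n$ is large, the result has a diagram with at most $B+(H-\frac12)\Gamma$ crossings, which is standard except for the strands of $\ell_J$.
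\end{proposition}
\begin{proof}
The union of the legs $i\ge1$, multiplied by $[1,\alpha]$, has a ball neighborhood which meets $\T$ only in an unknotted subarc of $\ell$. We redraw this subarc. For each $i\ge1$ take the copies of leg $i$ at $y=a_i$ and $y=b_i$, and the straight arc joining their ends on $x=2$. With the two copies of leg $0$, these arcs form an edge that follows the arc presentation of $J$. So this edge is $\ell_J$.

The straight arcs lie on parallel copies of the line $\gamma=\{x=2,\ z=0\}$. We move $\gamma$, and the copies with it, into the corridor. In the stations we simply translate it to the west, extending the legs.

In a barrier, $\gamma$ passes under the $r_i$ and then over the $s_i$. It is therefore isotopic to a curve in $x\le\frac32$ of the following form:
\begin{equation}\label{eq:ascending}
\parbox{0.85\textwidth}{the curve comes from the south below all wires, ascends, and leaves to the north above all wires; it passes the height of $r_i$ to the north of $r_i$, and the height of $s_i$ to the south of $s_i$.}
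\end{equation}
All such curves are isotopic in the complement of the wires, because the allowed positions at each height form a disc. The frame, the gate and $\ell^*$ lie below or above the heights in use. We choose the curve that, in the corridor, visits $r_1,s_1,r_2,s_2,\dots$ in this order along chords of the convex region, and steps across each visited wire and back. It has $O(k)$ crossings with the wires and the gate, and $O(k^2)$ with itself. The correct framings of all parallel copies differ from the blackboard framings by writhes, so they cost $O(k^2)$ further crossings.

Now $\ell_J$ passes barriers $\nu$ times, and $\ell^*$ passes them $\nu_0$ times, always in the corridor. The zigzag of leg $i$ is used only in the stations of $E_i$, where $\lambda_i$ has toll $\eps$. So the two edges cross edges of toll $\delta$ at most $2\alpha^2$ times, and their total length is at most $\nu+\nu_0+\frac15+C\eps$. The fences have total length at most $C\eps$. Here $C$ depends only on the cross-section and the columns. All crossings that are not yet counted and not in \eqref{eq:kinds} contribute $O(kW)=O(n^9)$. The total is at most $B+m(\nu+\nu_0+\frac12)\Gamma\le B+(H-\frac12)\Gamma$.
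\end{proof}

\section{The unknotted edge has no shortcut}
In this section we bound the cost of all diagrams of $\T$ from below.

\begin{theorem}\label{th:lower}
If $\eps$ is small and $u,t,n$ are successively large, then every diagram $D$ of $\T$ satisfies $\|D\|\ge B+H\Gamma$.
\end{theorem}

Assume that
\begin{equation}\label{eq:cheap}
 \|D\|<B+H\Gamma.
\end{equation}
Propositions~\ref{pr:rigid} and \ref{pr:knotted} below contradict each other, which proves the theorem.

\subsection{Position of the heavy edges}
We have $\|D\|=O(n^{19})$, while a crossing of two frame edges costs at least $\eps^2n^{20}$. So different frame edges do not cross. Erase the loops in their projections. After a homeomorphism of $\Pi$ fixing the boundary, what remains is the standard grid. From now on the frame serves only to define rows, columns and lengths.

The position of the pins forces any two wires of a barrier to cross, and every track to cross every wire. A standard wire has length at most $H+C\eps$, and a wire that leaves its barrier has length at least $H+\frac12$. So each wire either stays in its barrier and crosses each column line once, or exceeds its standard length by at least $\eps$. In particular, each of the first three kinds in \eqref{eq:kinds} costs at least as much in $D$ as in the standard diagram.

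By \eqref{eq:cheap}, only $O(n^{13})$ is available beyond the standard cost of the first two kinds. Since $W\Gamma=n^{15}$, every wire stays in its barrier and crosses each column line once, and every gate stays in its cell. Since $W^2=n^{10}$, there are only $O(n^3)=o(k)$ wire--gate crossings and surplus wire--wire crossings. Hence for each barrier there is a set $I$ of at least $k/2$ indices such that the wires $r_i,s_i$ with $i\in I$ miss the gate and cross each other exactly once.

The next lemma is the reason for the wires.

\begin{lemma}\label{la:gate}
For each marked point and each $j$, at most one of its tracks avoids $Z_j$.
\end{lemma}
\begin{proof}
Suppose that two tracks $X,X'$ lie over the disc $\Omega=\overline{\Pi\setminus Z_j}$. Keep only the wires $r_i,s_i$, $i\in I$, of barrier $j$. A simple path in the projection of the gate cuts $\Omega$ into a southern disc $\Omega^-$ and a northern disc $\Omega^+$. Each $s_i$ meets $\Omega$ in one arc in $\Omega^-$, and each $r_i$ in one arc in $\Omega^+$.

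The wires form a braid. So the group of their complement in $Q$ is that of the punctured west wall. It is the free product of the groups of the two halves of this wall, on either side of the pin of the gate. Abelianizing both factors, we get a homomorphism $\phi$ onto $S*R$, where $S$ and $R$ are free abelian with bases $(s_i)$ and $(r_i)$.

We claim that $\phi$ maps the group of the part over $\Omega^-$ into $S$. Indeed, this group is normally generated by the meridians on the west wall. So its image $G$ contains $S$ and is normally generated by $S$. By the Kurosh subgroup theorem $S$ is a free factor of $G$, hence $G=S$. In the same way, the group of the part over $\Omega^+$ is mapped into $R$.

Close $X$ up along $\partial Q$, passing below the west pins of the $s_i$ and above those of the $r_i$. In the standard tangle, $X$ is homotopic to a curve as in \eqref{eq:ascending} that lies on the west wall. Therefore
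\[
 \phi(X)=\prod_{i\in I}r_i^{\pm1}s_i^{\pm1},
\]
with the factors in increasing order. The vertical disc over the gate cuts $X$ into pieces whose images lie alternately in $S$ and in $R$. When their product is reduced, each syllable of the normal form comes from an interval of pieces, and these intervals are disjoint and ordered. A piece with nonzero coefficient of a wire crosses that wire. So $X$ contains disjoint subarcs $\xi_i$, $i\in I$, whose projections run from $r_i$ to $s_i$. Similarly $X'$ contains subarcs $\xi_i'$.

Let $i<i'$ be in $I$. Extend $\xi_i$ along $r_i$ and $s_i$, and $\xi'_{i'}$ along $r_{i'}$ and $s_{i'}$, to the west pins. The ends of the two resulting paths alternate on $\partial\Omega$. If the extensions along $s_i$ and $s_{i'}$ cross, we follow $s_i$ in the other direction instead, until it reaches $\partial\Omega$. This removes the crossing. The ends still alternate, because in this case the ends of $s_i$ and $s_{i'}$ alternate on $\partial\Omega^-$. If the extensions along $r_i$ and $r_{i'}$ cross, we do the same with $r_{i'}$.

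The two paths must meet. So $\xi_i$ meets $\xi'_{i'}\cup r_{i'}\cup s_{i'}$, or $\xi'_{i'}$ meets $r_i\cup s_i$. The meeting point determines the pair $(i,i')$, and it is a crossing unless it is a bead. We obtain $\binom{|I|}2-O(1)$ crossings, each of cost at least $w^2$. Since $k^2w^2=n^{14}$, this exceeds the available $O(n^{13})$.
\end{proof}

\begin{proposition}\label{pr:rigid}
In $D$, every track stays in its column and crosses each line between two rows once. The ties and fences of $Y_j$ lie over $Z_j$, and $\ell$ has length less than $\nu+1$.
\end{proposition}
\begin{proof}
Call a track \emph{regular} if it meets every zone. A regular track has at least the standard length $2(\alpha-1)H$, since it enters and leaves each zone. It is longer by at least $\eps$ unless it behaves as stated in the proposition. By Lemma~\ref{la:gate}, each marked point has fewer than $\alpha$ irregular tracks. Compared with the standard diagram, these save at most $C_1w\Gamma$ in total, with $C_1$ independent of $u,t,n$. The standard tie--frame cost is $C_2uw\Gamma$, with $C_2$ independent of $u,t,n$. By \eqref{eq:cheap}, the last two kinds in \eqref{eq:kinds} together exceed their standard cost by less than $H\Gamma\le w\Gamma$. We choose
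\[
 \eps u>C_1+1,\qquad \eps(t-\alpha)>C_1+C_2u+1.
\]

If a bead is outside its column, then at least $t-\alpha$ regular tracks leave that column. This is excluded by the choice of $t$.

Consider now the two ties of a segment of $Y_j$. They join beads in three consecutive columns, and their standard cost against the frame is $2\cdot2^\alpha\eps uw\Gamma$. If they stay in barrier $j'$, this cost is at least $(2^{j'-j}+2^{j-j'})2^\alpha\eps uw\Gamma$. If they stay in a station, it is at least $4\cdot2^\alpha\eps uw\Gamma$. If they cross an edge of toll $\frac12$ or $H$, it is at least $uw\Gamma$. So no pair of ties saves anything, and a pair that does not lie over $Z_j$ costs an extra $\eps uw\Gamma$ or more. This is excluded by the choice of $u$.

Thus all beads lie in their zones, all tracks are regular, and each kind in \eqref{eq:kinds} costs at least as much as in the standard diagram. Less than $H\Gamma$ remains. Since $\eps w>H$, the tracks behave as stated. No fence crosses an edge of toll $H$. Finally, the lengths of $\ell$ and $\ell^*$ add up to less than $H/m=\nu+\nu_0+1$, and $\ell^*$ has length at least $\nu_0$.
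\end{proof}

\subsection{Short routes are knotted}

\begin{proposition}\label{pr:knotted}
If the tracks, ties and fences in a diagram of $\T$ are placed as in Proposition~\ref{pr:rigid}, then $\ell$ has length at least $\nu+1$.
\end{proposition}
\begin{proof}
Suppose that the length is less than $\nu+1\le H$. Then $\ell$ avoids the zones. It visits barriers at most $\nu$ times, always in the corridor. We call a visit a \emph{passage} if it leads from one station to another.

Keep only $\ell$, the forests $Y_j$, and one track for each marked point. Each track is unknotted in $Q$ and has one arc over each cell of its column, so these arcs are unknotted. By an isotopy that preserves the prisms over the cells, we put the tracks in their standard, straight position. Their complement is covered by $\widetilde\Sigma\times[\frac34,\alpha+\frac14]$, where $\widetilde\Sigma$ is the universal cover of $\Sigma$ minus the marked points. Fix one lift of the union of the legs and the open doors, and lift $\ell$ starting from the lifted leg $0$. A \emph{sheet} is a component of the preimage of $\Sigma\setminus Y$. The \emph{base sheet} is the one containing the lift $\tilde o$ of $o$. Each passage takes place in one sheet.

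\emph{Step 1: every sheet other than the base sheet contains an even number of passages through barrier $j$.}
In the complement of the tracks and of the prism over $Z_j$, push $\ell$ to the south wall, the west wall and the north wall. This is a homotopy, with fixed ends, to a path $\beta\subset\partial Q$. It misses both the present and the standard position of $Y_j$. The homeomorphism between the two positions of $\T$ fixes $\beta$. So the standard $\ell$ is homotopic to $\beta$, and hence to the present $\ell$, in the complement of the tracks and the standard $Y_j$. Such a homotopy preserves the parity of intersections with each sheet at $y=j+\frac12$. The standard $\ell$ meets only the base sheet. This proves Step 1.

\emph{Step 2: choice of doors.}
The lifted doors of leg $i$ are disjoint lines, each of which separates the earlier from the later ones in $\widetilde\Sigma$. So a path that meets $q$ of them crosses the preimage of $\lambda_i$ at least $q-1$ times. The edge $\ell$ has at most $\nu+1$ subarcs in stations. Those in stations outside $E_i$ therefore meet at most $(\nu+1)(1+1/\delta)<f$ of these doors. Choose a door $d_i$ that none of them meets.

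Let $\widetilde\Sigma_i$ be the side of $d_i$ away from $\tilde o$. These sets are disjoint. Let $\widetilde\Sigma_0$ be the rest of $\widetilde\Sigma$. We say that a point of $\widetilde\Sigma_i$ has \emph{state} $i$. Along $\ell$, the state changes only between $0$ and some $i\ge1$, and only in a station of $E_i$.

The doors $d_i$ lie in the base sheet, so every other sheet has constant state. By \eqref{eq:twodiscs}, the part of the base sheet with state $0$ is a lift of the disc containing $o$, and it contains no point of the corridor. By Step 1, each barrier has an even number of passages of state $0$.

\emph{Step 3: the route of $\ell$.}
Consider the graph with vertices $(a,i)$, where $a$ is a station and $i$ a state. Join $(a,i)$ to $(a+1,i)$ for $i\ge1$, and join $(a,0)$ to $(a,i)$ for $a\in E_i$, $i\ge1$. The pairs $E_1,\dots,E_{\alpha-1}$ form a path from $a_0$ to $b_0$ through all stations, so this graph is a tree. The path in it from $(a_0,0)$ to $(b_0,0)$ has exactly $\nu$ edges of the first type. By Step 2, the passages and changes of state of $\ell$ add up, modulo $2$, to this path. Since $\ell$ makes at most $\nu$ visits, its visits are exactly these $\nu$ passages, in the order of the path.

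It follows that the lift of $\ell$ runs through a fixed chain of blocks. In each station $a$ the chain contains the product of that station with $\widetilde\Sigma_0\cup\bigcup_{i:\,a\in E_i}\widetilde\Sigma_i$. For each $i\ge1$, the blocks of the stations $a_i$ and $b_i$ are connected by the product of $\widetilde\Sigma_i$ with the rows between them.

Replace $\widetilde\Sigma$ by a large compact disc that meets each $d_i$ in an arc. The cover becomes a ball, and the blocks become balls. After a slight shrinking they form a tube whose core follows the arc presentation of $J$. The lift of $\ell$ runs through this tube from end to end, so its knot type has $J$ as a summand. On the other hand, $\ell$ is parallel into $\partial Q$ in the complement of the tracks, and the disc of parallelism lifts. So the lift of $\ell$ is unknotted. Since $J$ is nontrivial, this is a contradiction.
\end{proof}

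\section{From the tangle to knots}
Fix the parameters so that Proposition~\ref{pr:upper} and Theorem~\ref{th:lower} hold, and put $B_1=B+H\Gamma$.

\subsection{The links}
Let $O$ be a $3$-connected cubic plane graph that has $\Pi$ as a face, for example a prism. We place the pins in the interiors of distinct edges of $O$, and give $O$ an even weight larger than $2B_1$. Join the neighboring pins of $\ell$ and $\ell^*$ by two short edges of weight $m$, so that the light edges form a cycle with simple projection. The remaining edges form a $2$-connected graph with even weights. Subdivide them so finely that edges with a common vertex do not cross.

Replace each edge $e$ by $w_e$ parallel strands, and call the resulting spatial graph $G$. Group its strands into oriented \emph{loops}. The light strands form $m$ parallel loops, oriented alike. All other strands are paired with a neighbor on the same edge.

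Around each vertex draw $M=2B_1+3$ small concentric \emph{circles}, oriented alike. Separate the loops at the vertex: each enters the circles, turns, and leaves them, crossing each circle twice positively and no other loop. This defines a link $L$. Let $B_2$ be the number of crossings between loops and circles.

Next we choose $N$ \emph{joins}, that is, pairs of components that form a spanning tree on the set of components of $L$. Consecutive circles at a vertex are joined. Every other join consists of a loop and the first circle at one of its vertices. For each join choose a small disc $P_i$ pierced once, positively, by each of the two components. For a loop and a circle, we place it next to one of their crossings. Put $c_i=\partial P_i$ and $\widehat L=L\cup c_1\cup\dots\cup c_N$. The two components of a join form a closed $2$-braid with axis $c_i$. By $2$-connectedness and $M\ge3$,
\begin{equation}\label{eq:connected}
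\parbox{0.85\textwidth}{the linking graph of $\widehat L$ is connected, and remains so if we delete any one component, or any $c_i$ together with the two components of its join.}
\end{equation}
So Lemma~\ref{la:discs} applies to $\widehat L$ and the discs $P_i$.

Let $L_T$ be obtained from $L$ by inserting $T$ positive half twists at each $P_i$. It is a knot when $T$ is odd. Starting from $\ell_J$ instead of $\ell$, we obtain links $L^J$, $\widehat L^J$ and $L^J_T$. Proposition~\ref{pr:upper} gives
\begin{equation}\label{eq:upper}
 c(L_T^J)\le NT+B_1+B_2-\tfrac12\Gamma.
\end{equation}

\begin{proposition}\label{pr:even}
For even $T\ge0$ we have $c(L_T)\ge NT+B_1+B_2$.
\end{proposition}
\begin{proof}
Suppose that $L_T$ has a diagram on $S^2$ with fewer crossings.

\emph{Step 1: recovering $G$.}
Linking numbers force $NT+B_2$ crossings that involve circles. Fewer than $B_1$ crossings remain. So at each vertex $v$ there is a circle $C_v$, other than the first, that does not cross itself and crosses every other component exactly $2\lk$ times. Delete all other circles. This removes the twists. Lemma~\ref{la:discs} applies to the remaining link and the flat discs of the $C_v$: the loops at $v$ form a trivial closed braid with axis $C_v$, and (ii) follows from $2$-connectedness.

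In the diagram, the $C_v$ are disjoint simple closed curves. By (ii), the components not linking $C_v$ lie on one side of it. Call the other side the inside. Enclose the part of the link over the inside in a ball, bounded by an upper and a lower disc spanning $C_v$. Each loop at $v$ crosses $C_v$ once over and once under, so both discs are positive. By Lemma~\ref{la:discs}, the upper discs form a system isotopic to the flat one, and the balls are products. Collapsing the balls to points therefore gives a diagram of $G$ with fewer than $B_1$ crossings.

\emph{Step 2: choosing strands.}
On each edge of $O$ choose a strand without crossings. On every other edge choose a strand uniformly and independently at random, and discard the two short light edges. A crossing between strands of different edges $e,e'$ survives with probability at most $1/(w_ew_{e'})$. So some choice gives a diagram $D$ with $\|D\|<B_1$, in which $O$ has no crossings. It depicts $h(\T\cup O)$ for an orientation-preserving homeomorphism $h$ of $S^3$.

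\emph{Step 3: fixing the boundary of the box.}
By Whitney's theorem on $3$-connected plane graphs, we may assume that $O$ is in standard position and that $h$ fixes it. Each component of $\T$ has pins on two different edges of $O$, so it is drawn in the face $\Pi$.

Consider the flat ribbon neighborhood of $O$ and of short pieces of $\T$ at the pins. All its vertices are trivalent. So, up to isotopy, $h$ changes this ribbon only by twists along the edges. Every cycle of $O$ has writhe zero in both diagrams, so its total twist is zero. Each edge of the cubic graph is one of the three paths of a theta subgraph. Hence its total twist is zero as well.

Let $p$ be a pin, and take a path in $\T$ from $p$ to another pin $p'$. Close it up in $O$ in two ways, leaving $p$ in its two different directions and entering $p'$ from the same direction. In each diagram the two cycles have equal writhe. So the two half-edges at $p$ have equal twist, which must be zero. We may therefore assume that $h$ is the identity near $O$.

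The faces of $O$ other than $\Pi$ are discs whose interiors miss both graphs. Since the exterior of a connected graph is irreducible, we may also assume that $h$ fixes these discs, and then a regular neighborhood of their union. This neighborhood can be taken to be the complement of $Q$. So $D$ is a diagram of $\T$ with $\|D\|<B_1$, contrary to Theorem~\ref{th:lower}.
\end{proof}

\subsection{Long twist regions in minimal diagrams}
We now pass from even to odd $T$.

\begin{lemma}\label{la:hyperbolic}
For large odd $T$, the JSJ piece of the exterior of $L_T$ that contains the boundary is hyperbolic. The curves $c_i$ are distinct closed geodesics in it, whose lengths tend to zero as $T\to\infty$. If $m\ge2$, the same holds for $L_T^J$.
\end{lemma}
\begin{proof}
We first show that a sphere meeting $\widehat L$ in two points bounds a ball containing only an unknotted arc. By \eqref{eq:connected}, one side contains nothing but an arc of one component. This arc is unknotted, because all components are unknotted. In $\widehat L^J$ the only knotted components are the light loops. If $m\ge2$, such a loop has a longitude, namely a parallel loop, outside the ball. Suppose that the arc were knotted. The degree-one map onto the exterior of this summand would kill every null-homologous curve outside the ball, but not the longitude. So the claim holds for $\widehat L^J$ too. The rest of the proof is the same for both links.

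Put the JSJ tori of $\widehat L$ in minimal position with respect to the punctured discs $P_i$. Suppose that an intersection curve encloses one puncture. Compress a torus along an innermost such curve. By the previous paragraph, this torus is compressible or boundary parallel, which is impossible.

Suppose that a torus $F$ meets $P_i$ in an innermost curve enclosing both punctures. The enclosed disc is a meridian disc of a solid torus $V$ bounded by $F$. It meets each of the components $X,X'$ of the join once, and no other component. One of $X,X'$ is a circle, hence unknotted, so $V$ is unknotted. The other components in $V$ link nothing outside $V$. By \eqref{eq:connected}, the components other than $X,X',c_i$ all lie on the same side of $F$. They cannot lie outside $V$, since some other $c_{i'}$ links exactly one of $X,X'$. So the complementary solid torus contains only $c_i$. An annulus in $P_i$ makes $c_i$ parallel to its longitude. Thus $F$ is boundary parallel, which is again impossible.

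So the JSJ tori miss the discs $P_i$. Since the joins form a tree, all these discs and all boundary tori lie in one piece. It is hyperbolic by Theorem~\ref{th:facts}(d). By Theorem~\ref{th:facts}(e), the same is true for $L_1\cup c_1\cup\dots\cup c_N$. The exterior of $L_T$ is obtained from the exterior of this link by filling the $c_i$ along slopes that tend to infinity. We conclude by Theorem~\ref{th:facts}(c).
\end{proof}

\begin{proposition}\label{pr:odd}
For infinitely many odd $T$ we have $c(L_T)\ge c(L_{T-1})+N$.
\end{proposition}
\begin{proof}
Here $O(1)$ refers to $T\to\infty$.

\emph{Step 1: minimal diagrams have boundedly many twist regions.}
We use the Kauffman bracket in the variable $A$, see \cite{Kauffman}. If $\sigma$ is a positive half twist and $e$ is the cup--cap tangle, then
\[
 \sigma^T=A^T\cdot1+\frac{(-A^{-3})^T-A^T}{-A^2-A^{-2}}\;e.
\]
Insert this at all joins. The coefficient of $(-A^{-3})^{NT}$ is a nonzero multiple of the bracket of a fixed link, so it is nonzero. The standard diagram has writhe $NT+O(1)$. Hence the bracket of $L_T$, normalized by the writhe, has lowest degree $-6NT+O(1)$.

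Let $D_T$ be a minimal diagram of $L_T$, with $c$ crossings and writhe $\omega$. Let $b$ be the number of circles in its all-$A^{-1}$ state. The state sum bounds the lowest degree below by $-3\omega-c-2b+2$. Since $\omega\le c\le NT+O(1)$ and $b\le c+1$, we obtain
\[
 c-\omega=O(1),\qquad c-b=O(1).
\]
The graph of this state is connected, with $b$ vertices and $c$ edges, so its first Betti number is bounded. Since $D_T$ has no nugatory crossings, this graph has no vertices of degree one, and its vertices of degree two are bigons of $D_T$. So $D_T$ has boundedly many twist regions formed by such bigons.

Pass to a subsequence. Then $D_T$ arises from a fixed diagram by inserting $q_j\to\infty$ full twists at disjoint twice-punctured discs $P_j'$. Since $c-\omega$ is bounded, these twists are positive. Since their bigons are circles of the all-$A^{-1}$ state, the two strands are oriented alike. So $c_j'=\partial P'_j$ has linking number $2$ with the knot.

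\emph{Step 2: locating the geodesics $c_i$.}
Let $\mathcal X$ be the exterior of the fixed knot together with the curves $c'_j$. This link is non-split, and the exterior of $L_T$ is a filling of $\mathcal X$. Consider the JSJ tori of $\mathcal X$ and the boundary tori of the $c'_j$. Along a subsequence, each of them either always or never bounds a solid torus in the exterior of $L_T$. Let $V_1,V_2,\dots$ be the maximal solid tori that occur. Each $V_l$ contains some $c_j'$. In fixed coordinates on $\partial V_l$, its meridian is $\mu\pm(\sum_jq_j\omega_j^2)\lambda$. Here the sum runs over the $c'_j$ in $V_l$, and $\omega_j$ are their winding numbers. These are nonzero, because $c'_j$ links the knot. So the meridians tend to infinity.

Consider the pieces of $\mathcal X$ outside the $V_l$, filled by the adjacent $V_l$. For large $T$, hyperbolic pieces stay hyperbolic and Seifert fibered pieces stay Seifert fibered. None becomes a solid torus, by maximality and since $L_T$ is knotted. So the remaining tori are incompressible, and the hyperbolic JSJ pieces of the exterior of $L_T$ are the filled hyperbolic pieces. By Theorem~\ref{th:facts}(b),(c) and Lemma~\ref{la:hyperbolic}, we may assume that $c_i$ is the core of $V_i$ for $i=1,\dots,N$.

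\emph{Step 3: identifying the discs.}
For each $i\le N$ choose some $c'_j\subset V_i$. The corresponding punctured discs $P_j'$ are disjoint and incompressible in $\mathcal X$. Isotope them to meet $\partial V_1,\dots,\partial V_N$ in essential curves. Every curve on these tori has even linking number with $L_T$, so each intersection curve encloses both punctures.

The innermost curve on $P_j'$ lies on some $\partial V_l$. It has linking number $2$ with $L_T$, so it is a longitude of $V_l$. It is homotopic to $c'_j\subset V_i$ in the exterior of $L_T$. Distinct closed geodesics have no homotopic nonzero powers, so $l=i$. Extend the disc enclosed by this curve by an annulus in $V_i$ to the core $c_i$. We obtain disjoint positive discs for $c_1,\dots,c_N$. By Lemma~\ref{la:discs} they are isotopic to $P_1,\dots,P_N$.

Therefore, deleting one crossing from each of the $N$ chosen twist regions of $D_T$ undoes one half twist at each $P_i$. The result is a diagram of $L_{T-1}$ with $c(L_T)-N$ crossings.
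\end{proof}

\subsection{Satellites with few crossings: Proof of Theorems~\ref{th:sum} and \ref{th:pattern}}
\begin{proof}[Proof of Theorem~\ref{th:pattern}]
Take $n$ so large that also $\Gamma\ge2d$, and take a large odd $T$ as in Proposition~\ref{pr:odd}. By Proposition~\ref{pr:even} and \eqref{eq:upper},
\[
 c(L_T)\ge c(L_{T-1})+N\ge NT+B_1+B_2\ge c(L_T^J)+d.
\]
Let $P$ be the knot $L_T$ in the exterior of a small unknot around the $m$ strands of $\ell$. These strands are oriented alike, so $P$ has winding number and wrapping number $m$. By construction $P(U)=L_T$ and $P(J)=L_T^J$. The boundary of the exterior of a composite knot lies in a Seifert fibered piece. So the claims on primeness follow from Lemma~\ref{la:hyperbolic}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:sum}]
Apply Theorem~\ref{th:pattern} with $m=1$ and put $K=P(U)$. Then $P(J)=K\#J$, which is a satellite with companion $K$.
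\end{proof}

\subsection{Proof of the Corollary}
\begin{proof}[Proof of Corollary~\ref{co:orders}]
Apply Theorem~\ref{th:pattern} with $m=2$ and a nontrivial ribbon knot $J$. Put $K'=P(J)$ and $K=P(U)$. The exterior of $J$ has a degree-one map onto the exterior of $U$ that is a homeomorphism on the boundary. Extending it by the identity gives (1). Applying $P$ along a ribbon concordance between $J$ and $U$ gives (2).
\end{proof}

\end{document}
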